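\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ex}[theo]{Example}

\begin{document}

\title{Limit theorems for polynomially self-repelling random walks and their local times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a functional limit theorem for nearest-neighbour walks on $\Z$ in which an edge that has been crossed $n$ times has weight of order $n^{-\alpha}$, $\alpha>0$. T\'oth showed in 1996 that these walks are diffusive. Kosygina, Mountford and Peterson showed that they do not converge to the process suggested by his Ray--Knight theorem, and left open whether a scaling limit exists. We show that the walk and its local time field converge jointly to a continuous process, which we construct from a white noise. The limit satisfies an explicit equation driven by a Brownian motion, but it is not a semimartingale. We allow slowly varying and parity-dependent corrections to the weights, and we determine exactly when the diffusive limit persists. The proofs treat local times as semimartingales in the space variable.
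\end{abstract}

\section{Introduction}

Self-interacting random walks on $\Z$ are basic examples of processes with long memory. Given a weight function $w:\{0,1,\dots\}\to(0,\infty)$, the walk starts at $X_0=0$. When $X_k=y$, it moves to $y+1$ with conditional probability
\[
\frac{w(n_k(y))}{w(n_k(y))+w(n_k(y-1))},
\]
and to $y-1$ otherwise. Here $n_k(y)$ is the number of crossings of the edge $\{y,y+1\}$, in either direction, during the first $k$ steps. We study the rescaled path and local time field
\begin{equation}\label{resc}
Y^N_t:=\frac1N X_{\lfloor N^2t\rfloor},\qquad L^N_t(x):=\frac1N\, n_{\lfloor N^2t\rfloor}(\lfloor Nx\rfloor)
\end{equation}
as the real parameter $N$ tends to infinity. The next theorem collects the closest earlier results. None of them is used in our proofs.

\begin{theo}\label{known}
\begin{itemize}
\item[(i)] T\'oth \cite{T96}, polynomial case: Let $w$ be nonincreasing with $1/w(n)=c_0n^\alpha(1+c_1/n+O(n^{-2}))$ and $\alpha>0$. The profile $L^N$ at a single inverse local time converges to a multiple of a squared Bessel process of dimension one, with suitable reflection and absorption at zero. Moreover, $Y^N$ converges in law when evaluated at an independent exponential time.
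\item[(ii)] Kosygina, Mountford and Peterson \cite{KMP}, Liu and Wang \cite{LW}, asymptotically free case: If $w$ is monotone and tends to a positive constant in a sufficiently regular way, then $Y^N$ converges to a Brownian motion perturbed at its extrema.
\item[(iii)] Kosygina, Mountford and Peterson \cite{KMP}, case $w(n)=(n+1)^{-\alpha}$: The process $Y^N$ does not converge to any multiple of a Brownian motion perturbed at its extrema.
\item[(iv)] Kosygina and Peterson \cite{KP}, case $w(n)=e^{-\beta n}$ with $\beta>0$: The process $n^{-2/3}X_{\lfloor nt\rfloor}$ converges to a multiple of the true self-repelling motion of T\'oth and Werner \cite{TW}.
\end{itemize}
\end{theo}

The profile in (i) is that of a multiple of a perturbed Brownian motion, so (iii) removes the natural candidate for the limit. It leaves open whether the polynomially self-repelling walk has a scaling limit, and what that limit could be. We answer both questions under the following assumption: for some $\alpha>0$ and $\theta\in\R$,
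\begin{equation}\label{A}
n\left(\frac{w(n)}{w(n+1)}-1\right)\longrightarrow
\begin{cases}2\alpha\theta&\text{along even }n,\\ 2\alpha(1-\theta)&\text{along odd }n.\end{cases}
\end{equation}
T\'oth's weights satisfy \eqref{A} with $\theta=1/2$. We assume neither monotonicity nor a rate of convergence.

\begin{theo}\label{main}
Assume \eqref{A} and set $\kappa:=2\alpha+1$.
\begin{itemize}
\item[(i)] If $\theta<(\alpha+1)/\kappa$, then $(Y^N,L^N)$ converges in law to $(Y,L)$, uniformly on $[0,t]$ and $[0,t]\times\R$ for every $t$. The process $Y$ is continuous and self-similar with index $1/2$, and $L$ is its jointly continuous occupation density. The law of $Y$ depends only on $(\alpha,\theta)$ and is described in Theorem \ref{func}.
\item[(ii)] In the same regime there is a Brownian motion $B$, in the filtration of $Y$, such that
\begin{equation}\label{eqn}
\int_0^{Y_t}L_t(x)^\alpha dx-\theta\int_\R\sgn(x)L_t(x)^\alpha dx=\int_0^tL_s(Y_s)^\alpha dB_s .
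\end{equation}
The process $Y$ is not a semimartingale in any filtration.
\item[(iii)] If $\theta\ge(\alpha+1)/\kappa$, then $n^{-1/2}\max_{k\le n}|X_k|\to\infty$ in probability.
\end{itemize}
\end{theo}

For $\theta=1/2$, formal differentiation turns \eqref{eqn} into
\[
dY_t=dB_t-\tfrac\alpha2\,\partial_x\log L_t(Y_t)\,dt .
\]
We do not claim uniqueness for \eqref{eqn}, and we do not identify the correct scale in case (iii).

Our approach resembles the method of Campese, Lengert and Podolskij \cite{CLP}, which continues \cite{C17}. By Perkins' theorem \cite{P82}, Brownian local time is a semimartingale in the level, with volatility $2\sqrt L$. These authors therefore apply the limit theory of semimartingales in that variable, and treat separately the region where the volatility degenerates. The resemblance appears twice. First, finitely many profiles of the walk form a semimartingale in the level, and its characteristics converge. Second, the simplest of their high-frequency statistics in the level, the quadratic variation, shows that the profiles of $Y$ have a smaller volatility than a semimartingale would allow.

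Several other ingredients are borrowed. The Markov structure of the profiles of a walk goes back to Knight \cite{K63} and, for these models, to T\'oth \cite{T96}. The exponential clocks and the martingale behind \eqref{eqn} are from Davis \cite{D90}. A scale function that evolves with the local time also appears in \cite{LST}, and white-noise flows related to ours appear in \cite{AHS,DL}. Recovering a path from its profiles is the idea of \cite{TW}, and deducing convergence of the path from a joint Ray--Knight theorem is the strategy of \cite{KP}. We understand that this strategy is also being pursued for T\'oth's weights by Kosygina, Mar\^ech\'e, Mountford and Peterson. We have not seen that work, and we claim no priority for Proposition \ref{RK} in that case.

The main difficulty is tightness of the path, because a very fast excursion leaves no trace in the limiting profiles. To cross an interval quickly, however, the walk must make long excursions on both sides of the midpoint while the local time there grows by a small amount $\eta$. These two events depend on independent randomness, and each has probability $O(\eta)$. A union bound over $O(1/\eta)$ levels then excludes fast crossings.

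Section \ref{sec2} constructs the limit and shows that it is not a semimartingale. Section \ref{sec3} contains the remaining proofs.

\subsection*{Notation}
The letters $c,C$ denote positive constants that may change from line to line, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$. We write $\mathrm{BESQ}(\delta)$ for the squared Bessel process of dimension $\delta$. A family of step processes is called tight if it is bounded and asymptotically equicontinuous in probability on compact sets. Its limit points are then continuous.

\section{Definitions and preliminary results}\label{sec2}

Define
\begin{equation}\label{mu}
\mu_+:=\theta-\frac\alpha\kappa,\qquad \mu_-:=1-\theta-\frac\alpha\kappa,\qquad\text{so that}\quad \mu_++\mu_-=\frac1\kappa .
\end{equation}
The condition $\theta<(\alpha+1)/\kappa$ means $\mu_->0$, and we assume it throughout this section. Put $\mu(z)=\mu_-$ for $z<0$ and $\mu(z)=\mu_+$ for $z\ge0$. Let $W(du,dz)$ be a white noise on $(0,\infty)\times\R$, in which $z$ plays the role of time. For $x\in\R$ and $\ell\ge0$, let $\La=\La^{x,\ell}$ be the nonnegative continuous solution of
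\begin{equation}\label{sde}
\La(y)=\ell+2\int_x^y\mu(z)dz+2\int_x^y\int_0^{\La(z)}\Big(\frac u{\La(z)}\Big)^{\alpha}W(du,dz),\qquad x\le y\le\zeta .
\end{equation}
Here $\zeta$ is the first zero of $\La$ in $[x\vee0,\infty)$, and $\La=0$ after $\zeta$.

The covariation of two solutions with current values $s\le t$ has density
\[
\Gamma(s,t)=\Gamma(t,s):=\frac4\kappa\, s\,(s/t)^\alpha,\qquad \Gamma(0,0):=0 .
\]
In particular, $\kappa\La$ is a $\mathrm{BESQ}(2\kappa\mu_-)$ on the negative half-line and an absorbed $\mathrm{BESQ}(2\kappa\mu_+)$ on the positive half-line. Hence $\La(y)$ has no atoms in $(0,\infty)$ for $y>x$. The quadratic variation of the difference of two solutions has density
\begin{equation}\label{Q}
Q(s,t):=\frac4\kappa\Big(t-s+2s\big(1-(s/t)^\alpha\big)\Big)<4(t-s),\qquad 0\le s<t .
\end{equation}
The inequality holds because $s(1-(s/t)^\alpha)\le\alpha s\log(t/s)<\alpha(t-s)$. By \eqref{Q}, the Yamada--Watanabe argument gives pathwise uniqueness for \eqref{sde}. Weak existence follows from the proof of Proposition \ref{RK}. So the solutions are strong, and the joint law of any countable family of them is unique \cite{Ku}.

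Fix a countable set $\mathcal D\subset\R\times(0,\infty)$ that contains all points with rational coordinates. For $(x,\ell)\in\mathcal D$ and rational $y<x$, set
\begin{equation}\label{dual}
\La^{x,\ell}(y):=\sup\{u\in\Q\cap(0,\infty):\ \La^{y,u}(x)<\ell\},\qquad\sup\emptyset:=0 .
\end{equation}

\begin{theo}\label{func}
The following holds almost surely. For each $(x,\ell)\in\mathcal D$, the function $\La^{x,\ell}$ extends continuously to $\R$ and has compact support. The times
\[
T(x,\ell):=\int_\R\La^{x,\ell}(y)dy,\qquad (x,\ell)\in\mathcal D,
\]
are dense in $[0,\infty)$, and there is a unique continuous path $Y$ with $Y_{T(x,\ell)}=x$ for all $(x,\ell)\in\mathcal D$. This path has a jointly continuous occupation density $L$, and $L_{T(x,\ell)}=\La^{x,\ell}$.

The part of $\La^{x,\ell}$ to the left of $x$ is independent of the part to the right, and its mirror image has the law of the solution of \eqref{sde} started from $(-x,\ell)$. Under \eqref{A}, $(Y^N,L^N)$ converges in law to $(Y,L)$ in the sense of Theorem \ref{main}(i).
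\end{theo}

The monotone function $t\mapsto L_t(x)$ has at most countably many levels of constancy. Thus, for each $x$ and almost every $\ell$, the time $T(x,\ell)$ is almost surely the first time at which $L_\cdot(x)$ reaches $\ell$, once $(x,\ell)$ is added to $\mathcal D$.

We next compare the volatility of the profiles with that of a semimartingale. We use the theorem of Bouleau and Yor \cite{BY}, \cite[Theorem VI.1.21]{RY}. Let $\lambda$ be the local time of a continuous semimartingale, taken right-continuous in space, at a finite random time. Then, along deterministic partitions of $[a,b]$ with mesh tending to zero,
\begin{equation}\label{BY}
\sum_i\big(\lambda(x_{i+1})-\lambda(x_i)\big)^2\longrightarrow4\int_a^b\lambda(x)dx+\sum_{a<x\le b}\big(\lambda(x)-\lambda(x-)\big)^2
\end{equation}
in probability.

\begin{prop}\label{nonsemi}
If the process of Theorem \ref{func} satisfies \eqref{eqn}, then it is not a semimartingale in any filtration.
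\end{prop}

\begin{proof}
Suppose that $Y$ is a semimartingale, and let $M_t$ be the left side of \eqref{eqn}. By the continuity of $L$, uniformly for $s<t$ in a compact set and as $t-s\to0$,
\[
M_t-M_s=\big(L_s(Y_s)^\alpha+o(1)\big)(Y_t-Y_s)+O\Big(\int_\R\big(L_t(x)^\alpha-L_s(x)^\alpha\big)dx\Big).
\]
The last integral is an increment of a continuous nondecreasing function, so it does not contribute to quadratic variations. Comparison with the right side of \eqref{eqn} gives
\begin{equation}\label{qv}
L_t(Y_t)^{2\alpha}\,d\langle Y\rangle_t=L_t(Y_t)^{2\alpha}\,dt .
\end{equation}

Choose $0<\ell<\ell'$ such that $S:=T(0,\ell)$ is almost surely the first time at which $L_\cdot(0)$ reaches $\ell$. Then $Y_{S+\cdot}$ is a semimartingale. Let $\lambda$ be its local time at time $T(0,\ell')-S$, and write $\La=\La^{0,\ell}$ and $\La'=\La^{0,\ell'}$. For small $\ep$, the event that $\La>0$ on $[0,2\ep]$ has positive probability. On this event, \eqref{qv} shows that $d\langle Y\rangle_t=dt$ at all times $t\ge S$ with $Y_t\in[0,2\ep]$. The occupation time formula and right-continuity then give $\lambda=\La'-\La$ on $[0,2\ep)$.

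By \eqref{BY}, the quadratic variation of $\La'-\La$ on $[0,\ep]$ equals $4\int_0^\ep(\La'-\La)dy$ on this event. By \eqref{sde}, it equals $\int_0^\ep Q(\La,\La')dy$. Since $\La'>\La$ near $0$, the second quantity is strictly smaller by \eqref{Q}. This is a contradiction.
\end{proof}

\begin{ex}\rm
(i) For T\'oth's weights we have $\theta=1/2$ and $2\kappa\mu_\pm=1$, so we recover the Bessel dimension in Theorem \ref{known}(i). Perturbed Brownian motions are semimartingales, so Theorem \ref{main} also contains Theorem \ref{known}(iii).

(ii) The weights $(\lfloor n/2\rfloor+1)^{-\alpha}$ and $(\lceil n/2\rceil+1)^{-\alpha}$ are nonincreasing and asymptotically equivalent. The first has $\theta=0$ and gives a diffusive limit. The second has $\theta=1$ and gives a superdiffusive walk.

(iii) Let $\theta=\alpha/\kappa$. The Bessel dimensions are then $2$ and $0$. By the classical Ray--Knight theorems, each single profile $\La^{x,\ell}$ has the same law as for a Brownian motion with variance $\kappa t$. The same is therefore true of $T(x,\ell)$. For $q>0$ and bounded continuous $g$,
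\[
\int_0^\infty e^{-qt}\,\E[g(Y_t)]dt=\int_\R\int_0^\infty g(x)\,\E\big[e^{-qT(x,\ell)}\big]d\ell\,dx .
\]
It follows that $Y_t\sim\mathcal N(0,\kappa t)$ for all $t$, although $Y$ is not a semimartingale. \qed
\end{ex}

\section{Proofs}\label{sec3}

\subsection{Preliminary results}

Put $a_n:=1/w(n)$. Assumption \eqref{A} gives $a_{n+1}/a_n=1+O(1/n)$ and $n(a_{n+2}/a_n-1)\to2\alpha$. Hence $(a_n)$ is regularly varying with index $\alpha$. Moreover, $a_{2i+1}-a_{2i}=(\alpha\theta+o(1))a_{2i}/i$. The uniform convergence theorem and Karamata's theorem \cite{BGT} yield
\begin{equation}\label{rv}
\frac{a_{\lfloor Ns\rfloor}}{a_{\lfloor N\rfloor}}\to s^\alpha\ \text{ locally uniformly on }[0,\infty),\qquad
\sum_{i<m}(a_{2i+1}-a_{2i})=(\theta+o(1))a_{2m}.
\end{equation}

Suppose that the walk is at $y$ and has previously left $y$ exactly $i$ times to the right and $j$ times to the left. Then the right and left edges have weights $1/r_i$ and $1/b_j$, where
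\[
(r_i,b_i)=\begin{cases}(a_{2i},a_{2i+1}),&y>0,\\ (a_{2i},a_{2i}),&y=0,\\ (a_{2i+1},a_{2i}),&y<0.\end{cases}
\]
In each case $i(r_{i+1}/r_i-1)\to\alpha$ and $b_i/r_i=1+O(1/i)$.

We construct the walk with Rubin's clocks \cite{D90}. To each site attach independent standard exponential variables $\xi_i,\xi_i'$, $i\ge0$, independently over sites. The right and left clocks of the site ring at the times
\[
\mathcal R_n:=\sum_{i<n}r_i\xi_i,\qquad\mathcal B_n:=\sum_{i<n}b_i\xi_i',\qquad n\ge1 .
\]
The successive exits from the site follow the order of these rings. Let $\varphi_y(m)$ be the number of right rings at $y$ before the $m$-th left ring, with $\varphi_y(0)=0$. Define $\psi_y$ in the same way with the directions exchanged. Write $R(n):=\sum_{i<n}r_i$ and $\Delta_m:=\varphi_y(m)-m$.

\begin{lem}\label{urn}
At every site $y$ the following holds.
\begin{itemize}
\item[(a)] $\E[R(\varphi_y(m))\,|\,\xi']=\mathcal B_m$.
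\item[(b)] $\|\Delta_m\|_p\le C_p\sqrt m$ for all $p\ge1$.
\item[(c)] $\E[\Delta_m\Delta_{m'}]=\frac2\kappa\,m\,(m/m')^\alpha+o(m')$ as $m'\to\infty$, uniformly in $0\le m\le m'$.
\item[(d)] $\E[\Delta_m]\to\sgn(y)\theta-\alpha/\kappa$ as $m\to\infty$, where $\sgn(0)=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $J(t)$ be the number of right rings by time $t$. When $J=i$, the process $R(J(t))$ jumps by $r_i$ at rate $1/r_i$. Hence $\E[R(J(t)\wedge n)]=\E[t\wedge\mathcal R_n]$. Since $\mathcal R_n\to\infty$, monotone convergence gives $\E[R(J(t))]=t$. Now take $t=\mathcal B_m$, which is independent of $J$.

(b) Let $v=m\vee n\ge1$. The moment inequality for sums of independent variables and \eqref{rv} give
\[
\big\|\mathcal R_n-\mathcal B_m-(R(n)-R(m))\big\|_p\le C_p\sqrt v\,r_v,\qquad |R(n)-R(m)|\ge c|n-m|r_v .
\]
We have $\varphi_y(m)\ge n$ if and only if $\mathcal R_n\le\mathcal B_m$, almost surely. Markov's inequality therefore gives $\PP(|\Delta_m|>k)\le C_p((m+k)/k^2)^{p/2}$ for all $p$ and $k\ge1$. This implies (b).

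(c) For fixed $K$, Kolmogorov's inequality shows that
\[
\max_{|k|\le K\sqrt m}|\mathcal R_{m+k}-\mathcal R_m-kr_m|=o_\PP(\sqrt m\,r_m).
\]
Since $\mathcal R_{\varphi_y(m)}\le\mathcal B_m<\mathcal R_{\varphi_y(m)+1}$, part (b) gives
\[
m^{-1/2}\big(\Delta_m-(\mathcal B_m-\mathcal R_m)/r_m\big)\to0
\]
in probability, and then in $L^2$ by the moment bounds above. For $\ep m'\le m\le m'$ we obtain
\[
\E[\Delta_m\Delta_{m'}]=\frac{\sum_{i<m}(r_i^2+b_i^2)}{r_mr_{m'}}+o(m')=\frac{2m}\kappa\,\frac{r_m}{r_{m'}}+o(m').
\]
For $m<\ep m'$, both $\E[\Delta_m\Delta_{m'}]$ and the claimed main term are $O(\sqrt\ep\,m')$ by (b). This proves (c).

(d) Uniformly for $|k|\le K\sqrt m$,
\[
\frac{R(m+k)-R(m)}{r_m}-k=\frac{\alpha k^2}{2m}+o(1).
\]
For all $k\ge-m$, the left side is bounded in absolute value by $C(k^2/m)(1+|k|/m)^C$. We substitute $k=\Delta_m$ and take expectations, using (b) for uniform integrability. By (a) and (c),
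\[
\frac1{r_m}\sum_{i<m}(b_i-r_i)=\E[\Delta_m]+\frac\alpha\kappa+o(1).
\]
The left side tends to $\sgn(y)\theta$ by \eqref{rv}.
\end{proof}

Let $U_k(y)$ and $V_k(y)$ be the numbers of right and left exits from $y$ during the first $k$ steps. Counting crossings of $\{y-1,y\}$ gives
\begin{equation}\label{count}
U_k(y-1)+1_{\{y\le0\}}=V_k(y)+1_{\{X_k\ge y\}} .
\end{equation}
In particular, $n_k(y)$ differs by at most one from both $2U_k(y)$ and $2V_k(y+1)$. If $X_k<y$, the last exit from $y$, if there was one, went to the left. In that case $U_k(y)=\varphi_y(V_k(y))$. In every case $U_k(y)\le\varphi_y(V_k(y)+1)$. Therefore
\begin{equation}\label{rec}
U_k(y)\le\varphi_y\big(U_k(y-1)+1_{\{y\le0\}}\big),\qquad\text{with equality if }X_k<y .
\end{equation}

For integers $x$ and $m\ge0$, define the \emph{right curve} $Z=Z^{x,m}$ and the \emph{left curve} $\check Z=\check Z^{x,m}$ by
\begin{align*}
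Z(x)&=m,& Z(y)&=\varphi_y\big(Z(y-1)+1_{\{y\le0\}}\big),&&y>x,\\
\check Z(x+1)&=m+1_{\{x<0\}},& \check Z(y)&=\psi_y\big(\check Z(y+1)+1_{\{y\ge0\}}\big),&&y\le x .
\end{align*}
Both are nondecreasing in $m$. The right curves from $x$ use the clocks at sites $y>x$, and the left curves use those at sites $y\le x$. The two families are thus independent. Left curves are distributed as mirror images of right curves, so it is enough to prove estimates for right curves.

Let $\tau(x,m):=\sup\{k:U_k(x)\le m\}$. By \eqref{count}, \eqref{rec} and its mirror image, for every finite $k\le\tau(x,m)$,
\begin{equation}\label{prof}
U_k\le Z^{x,m}\ \text{ on }[x,\infty),\qquad V_k\le\check Z^{x,m}\ \text{ on }(-\infty,x+1].
\end{equation}
If $k=\tau(x,m)$ is finite, then the walk is at $x$ and is about to step right. Both relations in \eqref{prof} are then equalities.

By Lemma \ref{urn}, given $Z(y-1)=z$, the increment $Z(y)-z$ has bounded mean and $L^p$-norm at most $C_p\sqrt{1+z}$. As $z\to\infty$, its mean tends to $\mu_+$ if $y>0$ and to $\mu_-$ if $y<0$, and its second moment is asymptotic to $2z/\kappa$. For $0<\gamma\le2$, Taylor's formula therefore gives
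\begin{equation}\label{lyap}
\E[Z(y)^\gamma\,|\,Z(y-1)=z]-z^\gamma=\gamma z^{\gamma-1}\Big(\mu_\pm+\frac{\gamma-1}\kappa+o(1)\Big),\qquad \pm y>0 .
\end{equation}
The next lemma controls the increments of a curve and its behaviour near zero, where the volatility vanishes.

\begin{lem}\label{curve}
Let $Z=Z^{x,m}$ and fix $K\ge1$.
\begin{itemize}
\item[(a)] If $m,i,n\le KN$, then $\E[\max_{j\le n}|Z(x+i+j)-Z(x+i)|^4]\le C_KN^2n^2$.
\item[(b)] If $\mu_->0$, there is $\gamma\in(0,1)$ such that, for $x\ge0$ and $n\ge1$,
\[
\PP\big(\sup Z\ge n\ \text{ or }\ Z(x+n)>0\big)\le C(1+m)^\gamma n^{-\gamma}.
\]
\item[(c)] Let $\mu_->0$ and $m\le KN$, and fix $z_0$. The expected number of $y\in[x,x+KN]$ such that $Z(y)\le z_0$, and either $y<0$ or $Z(y)>0$, is $o(N)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The one-step bounds give, by induction, $\E[Z(x+j)]\le m+Cj$ and $\E[Z(x+j)^2]\le C(1+m+j)^2$. In the Doob decomposition of $Z$, the drift over $n$ steps is at most $Cn$. By Burkholder's inequality, the maximum of the martingale part has fourth moment at most $Cn^2\max_j\E[(1+Z(x+i+j))^2]$.

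(b) Choose $0<\gamma<1\wedge\kappa\mu_-$. By \eqref{mu}, the bracket in \eqref{lyap} has a negative limit for $y>0$. From each $z\ge1$ the curve jumps to the absorbing state $0$ with positive probability. Hence, if $A$ is large, $H(z):=z^\gamma+A1_{\{z>0\}}$ satisfies
\[
\E[H(Z(y))\,|\,Z(y-1)=z]-H(z)\le-cz^{\gamma-1},\qquad z\ge1,\ y>0 .
\]
So $H(Z)$ is a nonnegative supermartingale, and
\begin{equation}\label{green}
\PP(\sup Z\ge n)\le H(m)n^{-\gamma},\qquad \E\Big[\sum_{y\ge x}Z(y)^{\gamma-1}1_{\{Z(y)>0\}}\Big]\le CH(m).
\end{equation}
If $Z$ stays in $[1,n)$ for $n$ steps, the sum is at least $n^\gamma$. This proves (b).

(c) The sites $y\ge0$ contribute $O(N^\gamma)$, by \eqref{green} applied from the site $x\vee0$. For $y<0$, choose $\gamma'\in(0,1)$ with $\gamma'>1-\kappa\mu_-$, and take $z_1>z_0$ large. By \eqref{lyap}, the process $(Z\vee z_1)^{\gamma'}$ has nonnegative drift when $Z\ge z_1$. When $Z<z_1$, its drift is bounded below by a positive constant, because the curve can jump above $z_1$. Its expectation is $O(N^{\gamma'})$ by Jensen's inequality. Thus the expected number of visits below $z_1$ is $O(N^{\gamma'})$.
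\end{proof}

From now on, until the proof of Theorem \ref{main}(iii), we assume $\mu_->0$. By Lemma \ref{curve}(b), all curves have finite support. Then \eqref{prof} shows that every $\tau(x,m)$ is finite. For real $x$ and $\ell\ge0$ put
\[
T_N(x,\ell):=\frac{\tau(\lfloor Nx\rfloor,\lfloor N\ell/2\rfloor)}{N^2},\qquad
\La_N^{x,\ell}(y):=\frac2NZ^{\lfloor Nx\rfloor,\lfloor N\ell/2\rfloor}(\lfloor Ny\rfloor),\quad y\ge x .
\]
Left curves are rescaled in the same way. Up to $O(1/N)$, the profile $L^N_{T_N(x,\ell)}$ consists of the rescaled left and right curves from $(x,\ell)$. By Lemma \ref{curve}(a) and (b), its supremum and its support are bounded in probability. Its integral is $T_N(x,\ell)$, which is therefore bounded in probability as well.

\subsection{The limit theorem in the space variable}

\begin{prop}\label{RK}
Take finitely many points $(x_i,\ell_i)$, each with $\ell_i>0$ or with $\ell_i=0>x_i$. The curves $\La_N^{x_i,\ell_i}$ converge jointly in law, locally uniformly, to the solutions of \eqref{sde} driven by the same white noise. This remains true if the discrete starting sites and values are changed by bounded amounts.
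\end{prop}

\begin{proof}
The curves are tight by Lemma \ref{curve}(a). For one of them, let $\zeta_N$ be its first zero in $[x\vee0,\infty)$. These variables are tight by Lemma \ref{curve}(b). Let $(\La,\zeta)$ be a limit point, taken jointly with the other curves. Clearly $\La=0$ on $[\zeta,\infty)$.

Apply Lemma \ref{curve}(b) at the first point of $[x\vee0,\infty)$ where $\La_N\le\ep$. It shows that $\zeta_N$ follows within distance $\sqrt\ep$, except with probability $C\ep^{\gamma/2}+o(1)$. Letting $\ep\to0$, we see that $\zeta$ is the first zero of $\La$ in $[x\vee0,\infty)$.

Now take Doob decompositions in the common filtration generated by the clocks at sites up to $\lfloor Ny\rfloor$. By Lemmas \ref{urn}(d) and \ref{curve}(c), the drift of $\La_N$ equals
\[
2\int_x^{y\wedge\zeta_N}\mu(z)dz+o_\PP(1).
\]
By Lemma \ref{urn}(c), the predictable covariation of the martingale parts of two curves equals
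\[
\int_{x_i\vee x_j}^y\Gamma\big(\La_N^{x_i,\ell_i}(z),\La_N^{x_j,\ell_j}(z)\big)dz+o_\PP(1),\qquad y\ge x_i\vee x_j .
\]
The function $\Gamma$ is continuous, and the fourth moment bound gives the required uniform integrability. Hence every limit point is a continuous semimartingale with the drift and covariations of \eqref{sde}.

For $s\le t$ we have $\Gamma(s,t)=4\int_0^s(u/s)^\alpha(u/t)^\alpha du$. The representation theorem for martingale measures \cite{EM} therefore provides, on an extension of the probability space, a white noise for which all the limiting curves solve \eqref{sde}. Uniqueness in law completes the proof. Bounded changes of the starting data affect none of these steps.
\end{proof}

\subsection{Tightness}

Fix a time horizon $t_0$. In this subsection, ``with high probability'' means that the probability of failure can be made arbitrarily small, for all large $N$, by the indicated choice of parameters.

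\subsubsection{The local time field}

We have $T_N(0,\ell)\ge\int_0^1\La_N^{0,\ell}dy-O(1/N)$. By Proposition \ref{RK}, $T_N(0,\ell)>t_0$ with high probability when $\ell$ is large. The profile at that time has tight supremum and support. Hence, for large $K$ and with high probability,
\begin{equation}\label{loc}
|Y^N_t|\le K\quad\text{and}\quad\sup_xL^N_t(x)\le K\qquad\text{for all }t\le t_0 .
\end{equation}

Let $\eta,\delta\in(0,1)$. Consider the rescaled right curves from the points $(x,\ell)\in\delta\Z\times\eta\Z$ with $|x|\le K+1$ and $0\le\ell\le K+2$. There are $O(\delta^{-1}\eta^{-1})$ of them. By Lemma \ref{curve}(a), for large $N$, none of them moves by more than $\eta$ on $[x,x+2\delta]$, except with probability $C_K\delta\eta^{-5}$.

Let $t\le t_0$. By \eqref{prof} and monotonicity in time, the restriction of $L^N_t$ to $[x,\infty)$ lies, up to $O(1/N)$, between two of these curves, or between zero and one of them. The two bounds can be chosen to start within $2\eta$ of $L^N_t(x)$. Thus, with high probability when $\delta$ is small,
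\[
|L^N_t(y)-L^N_t(y')|\le C\eta\qquad\text{for all }t\le t_0,\ |y-y'|\le\delta .
\]
For $s<t$, the function $L^N_t-L^N_s$ is nonnegative and has integral at most $t-s+N^{-2}$. Together with the last bound, this gives
\[
\sup_y\big(L^N_t(y)-L^N_s(y)\big)\le2C\eta+(t-s+N^{-2})/\delta .
\]
Hence $L^N$ is tight.

\subsubsection{Coalescence of nearby curves}

The next estimate concerns exact coalescence of discrete curves, which cannot be read off from Proposition \ref{RK}.

\begin{lem}\label{coal}
Fix $0<k_0<k_1$. Let $m\le m'$ and $1\le n\le N$, and suppose that the sites $x+1,\dots,x+n$ are all positive or all negative. For large $N$, the probability that $Z^{x,m}$ and $Z^{x,m'}$ both stay in $[k_0N,k_1N]$ and do not meet on $[x,x+n]$ is at most $C(m'-m)/n$. The constant depends only on $k_0$, $k_1$ and $w$.
\end{lem}

\begin{proof}
Write $Z_j\le Z_j'$ for the values of the two curves at $x+j$. The sequences $(r_i)$ and $(b_i)$, and the indicator $e=1_{\{y\le0\}}$, are the same at all the sites involved. Put $r=r_{\lfloor N\rfloor}$ and
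\[
G_j:=\big(R(Z_j')-R(Z_j)\big)/r .
\]
As long as both curves lie in $[k_0N,k_1N]$, the quantity $G_j$ is comparable to $Z_j'-Z_j$.

Condition on the past and on the left clock at the next site. By Lemma \ref{urn}(a), the conditional mean of $G_{j+1}$ is $\sum_i(b_i/r)\xi_i'$, where $i$ runs over $Z_j+e\le i<Z_j'+e$. The ratios $b_i/r$ are bounded above and below, and
\[
\sum_ib_i/r\le(1+C/N)G_j,\qquad\sum_i(b_i/r)^2\ge cG_j .
\]
For $0\le\lambda\le1$, Jensen's inequality therefore gives
\[
\E\big[e^{-\lambda G_{j+1}}\,\big|\,\text{past}\big]\ge\prod_i\frac1{1+\lambda b_i/r}\ge\exp\Big(-G_j\big(\lambda+C\lambda/N-c\lambda^2\big)\Big).
\]

Let $\lambda_j:=A/(A+j)$. For $j\le N$ and $N\ge A$ we have $\lambda_j-\lambda_{j+1}\le\lambda_j^2/A$ and $1/N\le2\lambda_j/A$. If $A$ is a large constant, it follows that
\[
\lambda_j+C\lambda_j/N-c\lambda_j^2\le\lambda_{j+1}.
\]
Consequently $1-\exp(-\lambda_{n-j}G_j)$, set to zero once a curve has left $[k_0N,k_1N]$, is a supermartingale for $0\le j\le n$. Its initial value is at most $C(m'-m)/n$. On the event in the lemma, its final value is at least a positive constant.
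\end{proof}

\subsubsection{The path}

Fix $0<x<x'$. Let $E_N(\delta)$ be the event that, during some interval $[s,t]\subset[0,t_0]$ with $t-s\le\delta$, the process $Y^N$ takes a value at most $x$ and a value at least $x'$. We show that
\begin{equation}\label{cross}
\lim_{\delta\to0}\limsup_{N\to\infty}\PP(E_N(\delta))=0 .
\end{equation}
This implies tightness of $Y^N$. Indeed, on \eqref{loc} an oscillation larger than $5\rho$ crosses one of finitely many intervals $\pm[j\rho,(j+1)\rho]$ with $j\ge1$, and the law of the walk is symmetric.

Fix $x<z<z'<x'$. We choose the parameters in the following order.

\smallskip
(a) \emph{The local time at $z$ is not small.} Take $K$ as in \eqref{loc}. On $E_N(\delta)$ we have $t\ge T_N(z',0)$. By the mirror image of Proposition \ref{RK}, $\kappa L^N_{T_N(z',0)}(z)$ converges in law to a $\mathrm{BESQ}(2\kappa\mu_-)$ started from zero, evaluated at time $z'-z$. This variable is almost surely positive. So for small $\ell_0\in(0,1)$, with high probability, $E_N(\delta)$ forces $L^N_t(z)\ge2\ell_0$.

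\smallskip
(b) \emph{Nearby curves stay in a band.} Choose $\ep<\min(1,z-x,x'-z)$ small. By Lemma \ref{curve}(a), with high probability the rescaled left and right curves from $(z,\ell_0)$ and $(z,K+1)$ stay in $[\ell_0/2,K+2]$ within distance $\ep$ of $z$. By monotonicity, so do the curves from $(z,u)$ for all $u\in[\ell_0,K+1]$.

\smallskip
(c) \emph{A fast crossing needs two independent rare events.} Let $\eta<\ell_0/4$. Since $L^N$ is tight, for small $\delta$ and with high probability we have $L^N_t(z)-L^N_s(z)\le\eta$ whenever $0\le t-s\le\delta$ and $t\le t_0$. On $E_N(\delta)$ there is then $u\in\eta\Z$ with
\[
\ell_0\le u<u+4\eta\le K+1,\qquad T_N(z,u)\le s<t\le T_N(z,u+4\eta).
\]
Between these two inverse local times, the walk steps right from every site corresponding to $[z,z+\ep]$ and left from every site corresponding to $[z-\ep,z]$. By the equalities in \eqref{prof}, the right curves from $(z,u)$ and $(z,u+4\eta)$ do not meet within distance $\ep$, and neither do the left curves. All four curves stay in the band from (b).

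For fixed $u$, the event concerning the right curves is independent of the event concerning the left curves. By Lemma \ref{coal}, each has probability at most $C\eta/\ep$ for large $N$, where $C$ does not depend on $\eta$. There are $O(1/\eta)$ values of $u$, so the total probability is at most $C\eta/\ep^2$. Letting first $\delta\to0$ and then $\eta\to0$ proves \eqref{cross}.

\subsection{Proof of Theorem \ref{func}}

The family consisting of $Y^N$, $L^N$, the right curves $\La_N^{x,\ell}$ and the times $T_N(x,\ell)$, for $(x,\ell)\in\mathcal D$, is tight. Take a convergent subsequence and use Skorokhod's representation. Denote the limits by $Y$, $L$, $\La^{x,\ell}$ and $T(x,\ell)$. By Proposition \ref{RK}, the curves have the joint law of the solutions of \eqref{sde}.

Both $Y$ and $L$ are continuous. For continuous $g$ we have
\[
\int_0^tg(Y^N_s)ds=\int_\R g(y)L^N_t(y)dy+o(1).
\]
So $L$ is the occupation density of $Y$. In particular, $L_t$ has compact support and integral $t$. Passing to the limit in the equalities in \eqref{prof}, we get
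\begin{equation}\label{ident}
Y_{T(x,\ell)}=x,\qquad L_{T(x,\ell)}(y)=\La^{x,\ell}(y)\quad\text{for }y\ge x .
\end{equation}

Now let $y<x$ and $u>0$ be rational. If $u<L_{T(x,\ell)}(y)$, then $T(y,u)<T(x,\ell)$, and so $\La^{y,u}(x)\le\ell$. If $u>L_{T(x,\ell)}(y)$, the same argument gives $\La^{y,u}(x)\ge\ell$. The equality $\La^{y,u}(x)=\ell$ has probability zero. Hence $L_{T(x,\ell)}(y)$ is given by \eqref{dual}. This identifies the whole profile $L_{T(x,\ell)}$, and its integral $T(x,\ell)$, as a function of the right curves.

If $s<t$, then $L_t-L_s$ is continuous with positive integral. So there are rational $x$ and $\ell$ with $L_s(x)<\ell<L_t(x)$, and then $s<T(x,\ell)<t$. Thus the times $T(x,\ell)$ are dense, and \eqref{ident} determines $Y$, and with it $L$, as a measurable function of the right curves. The limit law is therefore the same along all subsequences.

Finally, the assertion about the left part of $\La^{x,\ell}$ follows from the independence of the left and right curves and from the mirror image of Proposition \ref{RK}. \qed

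\subsection{Proof of Theorem \ref{main}}

(i) The convergence is part of Theorem \ref{func}. Self-similarity follows from the identity $Y^{N\sqrt\lambda}_t=\lambda^{-1/2}Y^N_{\lambda t}$.

\medskip
(ii) Let $e_i:=X_i\wedge X_{i+1}$ and
\[
M_k:=\sum_{i<k}(X_{i+1}-X_i)\,a_{n_i(e_i)} .
\]
Each edge is chosen with probability proportional to the reciprocal of its factor $a_{n_i(\cdot)}$, so $M$ is a martingale. Successive crossings of an edge alternate in direction, and the first one points away from the origin. Hence
\[
M_k=\sum_y\sgn\big(y+\tfrac12\big)\sum_{j<n_k(y)}(-1)^ja_j,\qquad [M]_k=\sum_y\sum_{j<n_k(y)}a_j^2 .
\]
By \eqref{rv},
\[
\sum_{j<n}(-1)^ja_j=\big(1_{\{n\text{ odd}\}}-\theta+o(1)\big)a_n .
\]
The count $n_k(y)$ is odd exactly for the edges between $0$ and $X_k$.

Put $M^N_t:=M_{\lfloor N^2t\rfloor}/(Na_{\lfloor N\rfloor})$. By (i) and \eqref{rv}, jointly with $(Y^N,L^N)$, the process $M^N$ converges to the left side $M^\infty$ of \eqref{eqn}, and
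\[
[M^N]_t\longrightarrow\int_\R\int_0^{L_t(x)}u^{2\alpha}du\,dx=\int_0^tL_s(Y_s)^{2\alpha}ds .
\]
Stop these processes when $|Y^N_t|+\sup_xL^N_t(x)$ first exceeds $K$. The stopped processes $M^N$ and $[M^N]$ are bounded uniformly in $N$, and the stopping operation is almost surely continuous at the limit for all but countably many $K$. Hence $M^\infty$ is a continuous local martingale in the filtration of $Y$, with bracket $\int_0^tL_s(Y_s)^{2\alpha}ds$.

The occupation time formula gives
\[
\int_0^t1_{\{L_s(Y_s)=0\}}ds=\int_\R\int_0^{L_t(x)}1_{\{u=0\}}du\,dx=0 .
\]
By L\'evy's characterisation,
\[
B_t:=\int_0^tL_s(Y_s)^{-\alpha}1_{\{L_s(Y_s)>0\}}dM^\infty_s
\]
is a Brownian motion, and \eqref{eqn} holds. Proposition \ref{nonsemi} completes the proof of (ii).

\medskip
(iii) Now $\mu_-\le0$. Let $Z=Z^{-n,0}$, $\ep\in(0,1)$ and $\gamma=1+\ep$. By \eqref{lyap}, on the negative half-line the drift of $Z^\gamma$ is at most $C_\ep+4\ep Z^\ep$. By Jensen's inequality, $h_n:=\max_{-n\le y<0}\E[Z(y)^\gamma]$ satisfies
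\[
h_n\le C_\ep n+4\ep n\,h_n^{\ep/\gamma},\qquad\text{and so}\qquad h_n\le\max\big(2C_\ep n,(8\ep n)^\gamma\big).
\]
Since $\ep$ is arbitrary, $\max_{-n\le y<0}\E[Z(y)]=o(n)$.

Let $\sigma_n$ be the first time at which $|X|=n$. Up to that time the walk has not stepped right from $-n$. By \eqref{prof}, it has crossed each edge $\{y,y+1\}$ with $-n\le y<0$ at most $2Z(y)+1$ times. The edges to the right of the origin are treated by symmetry. Thus $\E[\sigma_n]=o(n^2)$. For every $K$ we conclude that
\[
\PP\Big(\max_{k\le n}|X_k|<K\sqrt n\Big)\le\PP\big(\sigma_{\lceil K\sqrt n\rceil}>n\big)\to0 .
\]
This proves (iii). \qed

\end{document}
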